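\documentclass[11pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{framed}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

\title{Maximal Independent Set and Maximal Matching\\ on a PRAM in Optimal Time and Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds a maximal independent set, or a maximal matching, of a graph with $n$ vertices and $m$ edges in $O(\log n/\log\log n)$ time and $O(m+n)$ work on an ARBITRARY CRCW PRAM, with high probability.\footnote{\emph{With high probability} means with probability at least $1-n^{-c}$ for any constant $c$ fixed in advance. We assume that $n$ is sufficiently large.} No CRCW algorithm with polynomially many processors is asymptotically faster. The best previous time bound for either problem was $O(\log n)$ and dates from 1986.

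We build on the idea behind the connectivity algorithm of Liu, Tarjan, and Zhong [SPAA'20]: shrink the graph, hand the spare processors to the remaining vertices, and let each vertex explore its surroundings through small hash tables. We use the tables to expose short certificates of membership in the random greedy independent set, and we test all candidate certificates at once.

The same analysis solves both problems in $O(\sqrt{\log n})$ rounds on an MPC with $n^{\delta}$ memory per machine and linear total memory. As a function of $n$, this improves the $O(\sqrt{\log n}\log\log n)$ bound of Ghaffari and Uitto [SODA'19].
\end{abstract}

\newpage
{\hypersetup{linkcolor=black}\tableofcontents}
\newpage

\section{Introduction}

Maximal independent set (MIS) and maximal matching are the basic symmetry-breaking problems of parallel computing. Sequentially, both are solved in linear time by scanning the vertices or edges and keeping each one that does not conflict with those already kept. In parallel, the difficulty is to make many such decisions at the same time.

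Karp and Wigderson \cite{KW85} put MIS in NC. In 1986, Luby \cite{Lub86} and Alon, Babai, and Itai \cite{ABI86} gave simple randomized algorithms for MIS, and Israeli and Itai \cite{II86} gave one for maximal matching. These algorithms remove a constant fraction of the edges per iteration in expectation, and they lead to $O(\log n)$ time on a CRCW (concurrent-read, concurrent-write) PRAM. Blelloch, Fineman, and Shun \cite{BFS12} showed that the sequential scan itself parallelizes when its order is random. Fischer and Noever \cite{FN20} proved that it then needs $\Theta(\log n)$ parallel iterations. Ghaffari and Haeupler \cite{GH21} obtained $O(\log n)$ time for MIS on the weaker EREW PRAM, which is optimal there. Recent work achieves polylogarithmic time with linear work, with high probability \cite{HM26a} and even deterministically \cite{HM26b}. On the CRCW PRAM, however, the time bound of 1986 has not to our knowledge been improved for general graphs, even with polynomially many processors (see, e.g., the accounts in \cite{BOSSS13,Har17}).

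Faster algorithms are known on the MPC (massively parallel computation) model. With $n^{\delta}$ memory per machine, Ghaffari and Uitto \cite{GU19} solve both problems in $O(\sqrt{\log\Delta}\log\log\Delta+\sqrt{\log\log n})$ rounds, where $\Delta$ is the maximum degree; see also Onak \cite{Ona18}. In terms of $n$ this is $O(\sqrt{\log n}\log\log n)$, which remains the best bound for general graphs \cite{BLMU26}. These algorithms gather a neighborhood on one machine and then simulate many iterations on it at no cost. A PRAM has to pay for that simulation.

For connected components, Liu, Tarjan, and Zhong \cite{LTZ20} showed that a PRAM can match a sublogarithmic MPC bound by using hashing. This suggests asking about symmetry breaking:

\begin{quote}
\emph{Can a CRCW PRAM find a maximal independent set or a maximal matching in $o(\log n)$ time, and can it do so with linear work?}
\end{quote}

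We show that it can, and we determine the randomized time complexity of both problems: it is $\Theta(\log n/\log\log n)$. Our method also removes the $\log\log n$ factor from the MPC bound.

\subsection{Computation Models and Main Results}

An ARBITRARY CRCW PRAM has synchronous processors and a shared memory of $O(\log n)$-bit words. Accessing a word, doing an arithmetic operation, and drawing a random word each take one step. Of several simultaneous writes to a cell, an arbitrary one takes effect. The \emph{work} is the number of processors times the running time.

An MPC has machines with $O(n^{\delta})$ words each, for a constant $\delta\in(0,1)$. In a round, every machine computes locally and then sends and receives $O(n^{\delta})$ words.

The input is a simple graph $G$ with numbered vertices and edges, given by \emph{adjacency arrays}: the $2m$ directed copies of the edges are stored in order of their tails, and each records its tail, head, and edge number.

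We first compute exactly the output of the sequential scan, with slightly more than linearly many processors.

\begin{theorem}[Random Greedy]\label{thm:greedy}
An ARBITRARY CRCW PRAM with $(m+n)\,2^{O(\log^{1/3}n)}$ processors can compute the greedy MIS for a uniformly random order of the vertices in $O(\log n/\log\log n)$ time, with high probability. The same holds for the greedy matching for a uniformly random order of the edges.
\end{theorem}

Two calls to this algorithm on smaller graphs give our main result.

\begin{theorem}[MIS and Maximal Matching]\label{thm:main}
An ARBITRARY CRCW PRAM with $O((m+n)\log\log n/\log n)$ processors can compute an MIS and a maximal matching of any graph in $O(\log n/\log\log n)$ time, with high probability.
\end{theorem}

The work is linear. The time is optimal as well, by a short reduction from parity.

\begin{theorem}[Lower Bound]\label{thm:lower}
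A randomized CRCW PRAM algorithm with $\mathrm{poly}(n)$ processors that finds an MIS, or a maximal matching, with probability at least $1/2$ needs $\Omega(\log n/\log\log n)$ time. This holds even if write conflicts are resolved by priority.
\end{theorem}

When local computation is free, the same analysis allows longer strides.

\begin{theorem}[Faster MPC Algorithm]\label{thm:mpc}
For every constant $\delta\in(0,1)$, an MPC with $O(n^{\delta})$ words per machine and $O(m+n)$ words in total can compute an MIS and a maximal matching in $O(\sqrt{\log n})$ rounds, with high probability.
\end{theorem}

Theorem~\ref{thm:mpc} improves the worst case over all $n$-vertex graphs. When $\Delta$ is small, the bound of \cite{GU19} is still better.

\subsection{Related Work and Technical Overview}

\subsubsection{Related Work}

Andoni et al.\ \cite{ASSWZ18} compute connected components on an MPC by giving each vertex a \emph{budget} of space in which to \emph{expand} its neighborhood. As the graph shrinks, the budgets grow doubly exponentially. Behnezhad et al.\ \cite{BDELM19} interleave expansion with shrinking, which turns a product of two costs into a sum. Liu, Tarjan, and Zhong \cite{LTZ20} bring this scheme to the PRAM, where a single sort or prefix sum already costs $\Omega(\log n/\log\log n)$ time. They store neighborhoods in hash tables of bounded size, and they declare a vertex \emph{dormant} when collisions leave its table incomplete. We take budgets, expansion through hash tables, dormancy, and interleaving from this line of work.

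The other ingredient is the structure of the random greedy MIS. One can decide whether a vertex belongs to it by recursing on the earlier neighbors \cite{NO08}. Yoshida, Yamamoto, and Ito \cite{YYI09} proved that this takes $O(1+m/n)$ calls on average, if the neighbors are visited in order and the recursion stops at the first one in the MIS. Fischer and Noever \cite{FN20} bounded the length of the paths in this recursion that alternate between the MIS and its complement. Mitrovi\'c and Sheu \cite{MS26} recently gave a tight analysis of its depth.

We need a bound that weighs size and depth together (Lemma~\ref{lem:potential}), and we prove it in full. The plan of the proof is that of \cite{FN20}: disjoint parts of the random order pay for successive vertices of a path, and a constant factor is saved by treating two steps together. The PRAM algorithms use only a weak form of the bound (Corollary~\ref{cor:levels}), which also follows from polynomial size and logarithmic depth of the recursion. We claim no novelty for that form.

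\subsubsection{Our Contributions}

For the analysis, we give each vertex a \emph{level}, the logarithm of a weighted count of the paths in its recursion. All levels lie in an interval of length $O(\log n)$. Suppose that all vertices of level less than $x$ have been decided. Then each MIS vertex of level less than $x+h$ has a \emph{certificate} of membership, which is a tree with $2^{O(h)}$ nodes. For a suitable $h=\Theta(\log\log n)$ the tree has $O(\log^{1/8}n)$ nodes. If all such certificates can be found in constant time, then $O(\log n/\log\log n)$ steps decide every vertex.

A CRCW PRAM can test all candidates for a short certificate in constant time. This trade of size for depth is classical (cf.\ \cite{CSV84}). The obstacle is that naming even one neighbor may take $\log n$ bits, so there are far too many candidates. Hash tables shorten the names. Every vertex hashes its undecided neighbors into a small table, and \emph{a collision is won by the earlier vertex}. Most neighbors may be lost. However, a vertex of low level depends only on its first few undecided neighbors, and these survive. A node of a certificate can therefore be named by a short sequence of table positions, and a whole certificate fits in $o(\log^{1/3}n)$ bits. The tables take $O(\log\log n)$ time to build, so we make them large enough to serve $\Theta(\log\log n)$ consecutive steps.

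To get linear work, we apply this algorithm only to small graphs. A call on a random sample lowers the maximum degree. A few iterations of Luby's algorithm then leave a graph that is small enough for a second call.

On an MPC, a machine can search for a certificate by itself, and $h$ can be as large as $\Theta(\sqrt{\log n})$. The bottleneck becomes the $\log h$ doubling steps that collect paths of length $h$. We overlap the expansions for $\log h$ consecutive steps. An expansion that is due $i$ steps from now needs $2^{O((i+1)h)}$ neighbors per vertex, but its paths have length only $h/2^i$, so all the expansions fit in the same budget. Pipelining of a related kind was used for trees and sparse graphs by Ghaffari, Grunau, and Jin \cite{GGJ20}.

\section{Preliminaries}

Throughout, $\log$ has base $2$, and
\[
N\coloneqq m+n,\qquad \tau\coloneqq\frac{\log n}{\log\log n},\qquad B\coloneqq 4^{\lceil\log^{1/3}n\rceil}.
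\]
These values refer to the input graph even when an algorithm runs on a subgraph. The \emph{size} of a graph is its number of vertices plus its number of edges.

\subsection{Framework}

\paragraph{Items and lists.}
We treat both problems as finding an MIS of a \emph{conflict graph} $\Gamma$. For MIS, $\Gamma$ is $G$. For matching, $\Gamma$ is the line graph of $G$, which is never constructed. The vertices of $\Gamma$ are called \emph{items}, $V$ is the set of items, and $\Gamma(v)$ is the set of neighbors of $v$. Note that $|V|\le n^2$.

The adjacency array of a vertex of $G$ is a \emph{list} of items: its neighbors in the case of MIS, and its incident edges in the case of matching. The \emph{lists of an item} are its own list in the first case, and the lists of its two ends in the second. Either way, each neighbor of $v$ lies in exactly one list of $v$, and these lists contain nothing else except possibly $v$.

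To \emph{accept} an item is to add it to the output. An item is \emph{decided} if it or one of its neighbors has been accepted. If accepted items are never adjacent and every item is decided, the output is an MIS of $\Gamma$.

\paragraph{Ranks.}
Every item $v$ has an independent \emph{rank} $r(v)$, exponentially distributed with mean $1$. An item of smaller rank is \emph{earlier}. For a suitable $M=\Theta(\log n)$, with high probability all ranks lie in $[e^{-M},M]$. The algorithms draw only the \emph{keys} $\lceil R(1-e^{-r(v)})\rceil$, which are uniform in $\{1,\dots,R\}$. Here $R=\mathrm{poly}(n)$ is a sufficiently large power of two. With high probability the keys are distinct and thus determine the order.

\paragraph{The greedy solution.}
Let $I$ be the greedy MIS, so $v\in I$ if and only if no earlier neighbor of $v$ is in $I$. We speak of \emph{in-items} and \emph{out-items}. The \emph{inhibitor} of an out-item is its earliest neighbor in $I$. An item is \emph{free at time $t$} if neither it nor any neighbor is an in-item of rank less than $t$. Let $A_t$ be the set of these items.

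We draw an \emph{arc} $v\to u$ if $u\in\Gamma(v)$ and $v\in A_{r(u)}$. Thus an in-item has arcs to all its earlier neighbors, and an out-item has arcs to its neighbors up to and including its inhibitor. In both cases, \emph{the arcs from $v$ lead to an initial segment, in rank order, of the earlier neighbors of $v$}. An arc is \emph{strong} if one of its ends is in $I$, and \emph{weak} otherwise. The only strong arc from an out-item leads to its inhibitor.

The algorithms that compute $I$ accept only in-items. Then an in-item is decided only by being accepted, so
\begin{equation}\label{eq:state}
\text{every decided neighbor of an undecided item is an out-item.}
\end{equation}

\subsection{Building Blocks}

We use two PRAM primitives. Prefix sums of $O(N)$ words take $O(\tau)$ time with $O(N/\tau)$ processors \cite{CV89}. The minimum of $s$ words takes $O(\log\log s)$ time with $s$ processors \cite{SV81}. On an MPC, sorting and prefix sums take $O(1)$ rounds and linear total memory \cite{GSZ11}, and hence so does a batch of table lookups.

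The remaining building block is a way to prove that an item is in $I$.

\begin{definition}\label{def:cert}
A \emph{certificate} for $v$ is a rooted tree whose nodes are labeled with undecided items. The root is labeled $v$, the label of each child is a neighbor of the label of its parent, and:
\begin{enumerate}
\item every node at odd depth has a child;
\item if a node at even depth has label $w$, then every undecided earlier neighbor of $w$ labels one of its children.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:sound}
If only in-items have been accepted and $v$ has a certificate, then $v\in I$.
\end{lemma}
\begin{proof}
We show, from the leaves up, that labels at even depth are in-items and labels at odd depth are out-items. A label at odd depth is adjacent to the label of a child, which is an in-item. For a label $w$ at even depth, each earlier neighbor either is decided, and then is an out-item by (\ref{eq:state}), or labels a child, and then is an out-item by induction. So $w\in I$.
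\end{proof}

The \emph{witness tree} of an undecided item $v$ has one node for each path that starts at $v$ and follows strong arcs through undecided items. The node is labeled with the last item of the path, and its children are the extensions of the path by one arc. By (\ref{eq:state}), the inhibitor of an undecided out-item is undecided. Hence the witness tree of an undecided in-item is a certificate.

\section{An \texorpdfstring{$O(\log n/\log\log n)$}{O(log n / log log n)}-time Greedy Algorithm}\label{sec:greedy}

In this section we prove Theorem~\ref{thm:greedy}. We start with the usual parallel greedy algorithm and use it to introduce our measure of progress.

\subsection{Vanilla Algorithm}

\begin{framed}
\noindent Vanilla algorithm: draw the ranks; repeat \{\textsc{local-min}\} until all items are decided.

\smallskip
\noindent\textsc{local-min}: accept every undecided item that has no undecided earlier neighbor.
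\end{framed}

\begin{definition}\label{def:level}
Let $\gamma\coloneqq1.1$ and $\eta\coloneqq0.1$. The \emph{potential} of an item is defined, in rank order, by
\[
\phi(v)\coloneqq\one[v\in I]\,r(v)^{11}+\gamma\sum_{v\to u\text{ strong}}\phi(u)+\eta\sum_{v\to u\text{ weak}}\phi(u).
\]
The \emph{level} of $v$ is $\ell(v)\coloneqq\log_\gamma\phi(v)$. An execution has \emph{reached} $x$ if every undecided item has level at least $x$.
\end{definition}

Levels depend only on the ranks, may be negative, and are never computed. The following lemma is proved in \S\ref{sec:potential}.

\begin{lemma}\label{lem:potential}
Let $\mathcal{E}$ be the event that all ranks are at most $M$. Then $\E\bigl[\one_{\mathcal{E}}\sum_{v}\phi(v)\bigr]=O(|V|M^{11})$.
\end{lemma}

\begin{corollary}\label{cor:levels}
There is a power of two $L=\Theta(\log n)$ such that, with high probability, all levels lie in $(-L,L)$.
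\end{corollary}
\begin{proof}
If all ranks are at least $e^{-M}$, then every in-item has potential at least $e^{-11M}$. So does every out-item, through its inhibitor. The upper bound follows from Lemma~\ref{lem:potential} and Markov's inequality.
\end{proof}

So an execution has reached $-L$ when it starts, and it is finished when it reaches $L$. The next lemma says that items of low level are easy to decide.

\begin{lemma}\label{lem:small}
Suppose that the execution has reached $x$, and let $v$ be an undecided item with $\ell(v)<x+h$. Then:
\begin{enumerate}
\item[(i)] $v$ has arcs to fewer than $10\gamma^h$ undecided items;
\item[(ii)] the witness tree of $v$ has depth less than $h$ and fewer than $10\gamma^h$ nodes, and all its labels have level at most $\ell(v)$.
\end{enumerate}
Moreover, once all in-items of level less than $x+h$ are accepted, the execution has reached $x+h$.
\end{lemma}
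\begin{proof}
Each arc to an undecided item contributes at least $\gamma^x/10$ to $\phi(v)<\gamma^{x+h}$. This gives (i).

For (ii), note that the level drops by at least $1$ along a strong arc. This bounds the depth and the levels of the labels. Let $d(f)$ be the depth of a leaf $f$. Unfolding Definition~\ref{def:level} along the tree gives $\phi(v)\ge\sum_f\gamma^{d(f)}\gamma^x$. Since $\gamma^d\ge1+d/10$, the number of nodes is at most
\[
\sum_f(d(f)+1)\le10\sum_f\gamma^{d(f)}<10\gamma^h.
\]
The last claim holds because an out-item has a higher level than its inhibitor.
\end{proof}

For $h=1$ the witness tree is a single node, which gives the following.

\begin{corollary}\label{cor:vanilla}
If the execution has reached $x$, then after one \textsc{local-min} it has reached $x+1$.
\end{corollary}

\subsection{Algorithmic Framework}

Our goal is to gain $\Theta(\log\log n)$ levels per unit of time. Set
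\[
h\coloneqq\left\lfloor\tfrac18\log_\gamma\log n\right\rfloor,\qquad Q\coloneqq\lceil10\gamma^h\rceil=O(\log^{1/8}n),\qquad T\coloneqq\lceil\log\log n\rceil.
\]
Let $W$ be the least power of two that is at least $10\gamma^{hT}$, so $W=2^{O((\log\log n)^2)}$. Every item and every list entry has a budget of $\sqrt B$ processors.

\begin{framed}
\noindent Greedy algorithm: draw the ranks; repeat \{\textsc{expand}; repeat \{\textsc{certify}\} $T$ times\} until all items are decided.

\smallskip
\noindent\textsc{expand}: build a hash table of earlier neighbors for every undecided item, and follow the tables to depth $h$.

\smallskip
\noindent\textsc{certify}: accept every item for which the tables contain a certificate with at most $Q$ nodes.
\end{framed}

An iteration of the outer loop is a \emph{phase}, and an iteration of the inner loop is a \emph{round}.

\subsection{The Expansion}

Every list has a hash table with $J=\Theta(\log n)$ rows and $2W$ columns, where $J$ is a power of two. Let $K\coloneqq4WJ$. An \emph{address} is a string of length at most $h$ over $\{1,\dots,K\}$, and $\varepsilon$ is the empty string.

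\begin{framed}
\noindent\textsc{expand}:
\begin{enumerate}
\item For each list and each row of its table: hash every undecided item of the list to an independent, uniformly random column. Each cell keeps the earliest item hashed to it.\label{st:hash}
\item For each undecided $v$: copy the tables of the lists of $v$ into a table $H(v)$ with $K$ cells. Erase the entries that are not earlier than $v$.\label{st:copy}
\item For each undecided $v$: mark $v$ as \emph{dormant} for this phase if some undecided earlier neighbor of $v$ is missing from $H(v)$.\label{st:dormant}
\item For each undecided $v$: set $v[\varepsilon]\coloneqq v$. For each address $\sigma p$, in order of length, let $v[\sigma p]$ be the content of cell $p$ of $H(v[\sigma])$. It is blank if that cell or $v[\sigma]$ is blank.\label{st:follow}
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:expandtime}
The \textsc{expand} takes $O(\log\log n)$ time within the budgets.
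\end{lemma}
\begin{proof}
In Step~(\ref{st:hash}), each cell is a minimum over one list, so $K$ processors per list entry suffice. Step~(\ref{st:copy}) takes constant time. For Step~(\ref{st:dormant}), each list entry tests in constant time whether it occurs in the table of its list. Each list then finds its earliest missing undecided item by one more minimum. An item $v$ is dormant exactly when this item is earlier than $v$ for one of the lists of $v$. Step~(\ref{st:follow}) takes $O(h)$ time with one processor per address, and there are at most $2K^h=2^{O((\log\log n)^3)}$ addresses.
\end{proof}

\begin{lemma}\label{lem:tables}
Suppose that the execution has reached $x$ when a phase begins. Let $X$ be the set of items that are undecided at that moment and have level less than $x+hT$. With high probability, $u\in H(w)$ for every $w\in X$ and every arc $w\to u$ with $u$ undecided. In particular, no in-item of $X$ is dormant.
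\end{lemma}
\begin{proof}
Consider the list of $w$ that contains $u$. Since the arcs from $w$ lead to an initial segment of its earlier neighbors, $w$ has an arc to every item of this list that is earlier than $u$. By Lemma~\ref{lem:small}(i), fewer than $W$ of these items are undecided. So in each row, independently, $u$ is kept with probability at least $1/2$. It is missing from all rows with probability at most $2^{-J}$, and we take a union bound over all list entries. The last claim holds because an in-item has arcs to all its earlier neighbors.
\end{proof}

\subsection{The Certification}

\begin{framed}
\noindent\textsc{certify}: for each undecided $v$ and each nonempty set $C$ of at most $Q$ addresses: accept $v$ if all of the following hold at the beginning of the round.
\begin{enumerate}
\item $C$ is closed under taking prefixes, and $v[\sigma]$ is an undecided item for every $\sigma\in C$.
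\item Every $\sigma\in C$ of odd length has an extension $\sigma p\in C$.
\item For every $\sigma\in C$ of even length, $v[\sigma]$ is not dormant, and every undecided item in $H(v[\sigma])$ equals $v[\sigma p]$ for some $\sigma p\in C$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:certify}
The \textsc{certify} accepts only in-items and takes $O(1)$ time within the budgets.
\end{lemma}
\begin{proof}
The table of an item that is not dormant contains all its undecided earlier neighbors throughout the phase. So a set $C$ that passes the test, with labels $v[\sigma]$, is a certificate for $v$, and Lemma~\ref{lem:sound} applies.

Represent $C$ as a $Q$-tuple of addresses, with repetitions allowed. Such a tuple has
\[
O(Qh\log K)=O(\log^{1/8}n\,(\log\log n)^3)=o(\log B)
\]
bits. Each of the three conditions is a formula with a constant number of nested ANDs and ORs over $\mathrm{poly}(Q,K)$ constant-time tests. Thus $\mathrm{poly}(Q,K)$ processors check one tuple in constant time by concurrent writes. The budget of $v$ provides such a group for every tuple, and each processor reads its tuple off its own index. Finally, every list that contains an accepted item is flagged, and every item that is accepted or has a flagged list is marked as decided.
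\end{proof}

\begin{lemma}\label{lem:phase}
If the execution has reached $x$ when a phase begins, then with high probability it has reached $x+hT$ when the phase ends.
\end{lemma}
\begin{proof}
Assume the conclusion of Lemma~\ref{lem:tables}. We show by induction on $j\le T$ that the execution has reached $x+jh$ after round $j$. Let $v$ be an in-item with $\ell(v)<x+jh$ that is undecided when round $j$ begins. By Lemma~\ref{lem:small}(ii), its witness tree has depth less than $h$, has at most $Q$ nodes, and has all its labels in $X$. By Lemma~\ref{lem:tables}, the label of each child occurs in the table of the label of its parent, and no label at even depth is dormant. Choosing one table position for each child turns the tree into a set of addresses that passes the test. So $v$ is accepted, and the last claim of Lemma~\ref{lem:small} completes the induction.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:potential}}\label{sec:potential}

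\subsubsection{Setup}

Give every item an independent Poisson clock of rate $1$, and let $r(v)$ be the time of the first ring of $v$. Let $\Pi\subseteq V\times(0,\infty)$ be the set of all rings. The greedy solution arises from the following process: when a free item rings, it joins $I$, and from then on neither it nor its neighbors are free. No item is free after its first ring, so later rings have no effect. We shall also run this process on $\Pi\cup F$, where $F$ is a fixed finite set of \emph{extra rings} at distinct times. In every case $A_t$ is determined by the rings before time $t$, and it only shrinks as $t$ grows.

We use two standard facts about Poisson processes. First, let $S_t$ be a set of items that is determined by the rings before time $t$, and possibly by independent randomness. Call an interval $[s,s')$ \emph{quiet} if no $(u,t)\in\Pi$ has $t\in[s,s')$ and $u\in S_t$. Such rings occur at rate $|S_t|$, and the corresponding exponential martingale gives, conditioned on the rings before $s$,
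\begin{equation}\label{eq:mart}
\E\left[\one[\text{quiet}]\exp\left(\int_s^{s'}|S_t|\,dt\right)\right]\le1.
\end{equation}
Second, the multivariate Mecke equation \cite[Theorem 4.4]{LP17} says that for every measurable $f\ge0$,
\begin{equation}\label{eq:mecke}
\E\sum_{\text{distinct }\xi_1,\dots,\xi_k\in\Pi}f(\xi_1,\dots,\xi_k,\Pi)=\int\E\bigl[f(\xi_1,\dots,\xi_k,\Pi\cup\{\xi_1,\dots,\xi_k\})\bigr]\,d\xi_1\cdots d\xi_k.
\end{equation}
Here integrating over a ring means summing over its item and integrating over its time.

\subsubsection{Short Free Paths}

An item with many free neighbors is unlikely to stay free. The next lemma quantifies this for paths of one and two edges.

\begin{lemma}\label{lem:steps}
Fix the extra rings $F$, an item $v$, and times $0\le s<s'$, and let $\lambda\coloneqq s'-s$. For $q\in\{1,2\}$, let $X_q$ be the number of induced paths in $\Gamma$ that have $q$ edges, start at $v$, and lie in $A_{s'}$. Conditioned on the rings before $s$,
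\[
\E[X_q]\le\frac{q}{(e\lambda)^q},\qquad\text{and}\qquad\Pr[X_1\ge D]\le e^{-\lambda D}\quad\text{for all }D>0.
\]
\end{lemma}
\begin{proof}
Let $Z_t\coloneqq\Gamma(v)\cap A_t$ and $\Lambda\coloneqq\int_s^{s'}|Z_t|\,dt$. If $v\in A_{s'}$, then $[s,s')$ is quiet for $S_t=Z_t$. So (\ref{eq:mart}) gives $\E[\one[v\in A_{s'}]e^{\Lambda}]\le1$. Both claims about $X_1$ follow, because $\Lambda\ge\lambda X_1$ and $e^y\ge ey$ for all $y$.

For $z\in\Gamma(v)$, let $Y_t(z)$ be the set of neighbors of $z$ in $A_t$ that are neither $v$ nor adjacent to $v$, and let $b_z\coloneqq|Y_{s'}(z)|$. Let $Z\coloneqq Z_{s'}$ if $v\in A_{s'}$, and $Z\coloneqq\emptyset$ otherwise. Then $X_2=\sum_{z\in Z}b_z$.

Fix $x\in(s,s')$. At time $x$, pick $z\in Z_x$ uniformly at random, unless $Z_x$ is empty. Let $S_t$ be $Z_t$ until $z$ is picked, and the disjoint union $Z_t\cup Y_t(z)$ afterwards. If $z\in Z$, then both $v$ and $z$ stay free, so the interval is quiet. Also $\int_s^{s'}|S_t|\,dt\ge\Lambda+(s'-x)b_z$. Hence (\ref{eq:mart}) gives
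\[
\E\left[\sum_{z\in Z}e^{\Lambda}\cdot\frac{e^{(s'-x)b_z}}{|Z_x|}\right]\le1.
\]
Now average over $x\in(s,s')$. The average of the fraction is at least its geometric mean. The geometric mean of the numerator is $e^{\lambda b_z/2}$. That of the denominator is at most its average, which is $\Lambda/\lambda$. Therefore
\[
1\ge\E\left[\sum_{z\in Z}\lambda\cdot\frac{e^{\Lambda}}{\Lambda}\cdot e^{\lambda b_z/2}\right]\ge\E\left[\sum_{z\in Z}\lambda\cdot e\cdot\frac{e\lambda b_z}{2}\right]=\frac{(e\lambda)^2}{2}\E[X_2].\qedhere
\]
\end{proof}

\subsubsection{Counting Chains}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
A \emph{chain} is a sequence $v_0,\dots,v_k$ with $v_0\in I$ and $v_{i+1}\to v_i$ for all $i<k$. Its \emph{weight} is $r(v_0)^{11}$ times a factor $\gamma$ for each strong arc and a factor $\eta$ for each weak arc. By Definition~\ref{def:level}, $\sum_v\phi(v)$ is the total weight of all chains. On $\mathcal{E}$, the chains with $k=0$ contribute at most $|V|M^{11}$. From now on let $k\ge1$.

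\smallskip\noindent\emph{Blocks.}
We cut a chain into subpaths called blocks. Block $0$ is $v_0,v_1$. Each further block starts at the last item $v_i$ of the previous block, as long as $i<k$. It is $v_i,v_{i+1},v_{i+2}$ if $v_i\in I$ and $i+2\le k$, and it is $v_i,v_{i+1}$ otherwise. Let $q_j\in\{1,2\}$ be the number of edges of block $j$. The \emph{pattern} of the chain is $(q_1,\dots,q_p)$, where $p\ge0$. Put $i_j\coloneqq q_1+\dots+q_j$. Then $i_0=0$ and $i_p=k-1$, and block $j\ge1$ runs from $v_{i_{j-1}+1}$ to $v_{i_j+1}$.

Every block is an induced path. Indeed, in a block with two edges, $v_{i+2}$ is still free at time $r(v_{i+1})>r(v_i)$, so it is not adjacent to the in-item $v_i$.

Let $1<j<p$, and suppose that block $j$ has one edge and starts at $v_i$. Then $v_i\notin I$. Also $v_{i-1}\notin I$, because it is either the middle item of a block with two edges or the start of a block with one edge that is neither block $0$ nor the last block. So the arc $v_i\to v_{i-1}$ is weak. Hence all but at most two of the indices $j\ge1$ with $q_j=1$ account for distinct weak arcs, and the weight of the chain is at most
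\begin{equation}\label{eq:weight}
\gamma\eta^{-2}\,r(v_0)^{11}\prod_{j=1}^pw_{q_j},\qquad\text{where }w_1\coloneqq\gamma\eta\text{ and }w_2\coloneqq\gamma^2.
\end{equation}

\smallskip\noindent\emph{Time intervals.}
Fix a pattern and times $0<t_0<\dots<t_{k-1}\le M$. Define
\[
s_0\coloneqq t_0/2,\qquad g_j\coloneqq t_{i_j}-s_j,\qquad s_j\coloneqq s_{j-1}+q_jg_{j-1}/10\quad(j\ge1).
\]
Then $g_0=t_0/2$, and for $j\ge1$,
\begin{equation}\label{eq:lag}
g_j=(1-q_j/10)\,g_{j-1}+(t_{i_j}-t_{i_{j-1}})>0,\qquad s_{j-1}<s_j<t_{i_{j-1}}.
\end{equation}
Consider a chain with this pattern and with $r(v_i)=t_i$ for all $i<k$. Block $0$ lies in $A_{t_0}$, and block $j\ge1$ lies in $A_{t_{i_{j-1}}}$. Consequently,
\begin{equation}\label{eq:adm}
\text{for }j=0,\dots,p,\text{ block }j\text{ is an induced path in }A_{s_j}.
\end{equation}

Call a sequence of items $v_0,\dots,v_k$ \emph{admissible} if, when cut according to the fixed pattern, it satisfies (\ref{eq:adm}) in the process with extra rings $(v_0,t_0),\dots,(v_{k-1},t_{k-1})$. Let $a(t_0,\dots,t_{k-1})$ be the expected number of admissible sequences. Let $\Sigma$ be the expectation of $\one_{\mathcal{E}}\sum r(v_0)^{11}$, where the sum is over the chains with the fixed pattern. By (\ref{eq:mecke}),
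\[
\Sigma\le\int_{0<t_0<\dots<t_{k-1}\le M}t_0^{11}\,a(t_0,\dots,t_{k-1})\,dt_0\cdots dt_{k-1}.
\]

We count admissible sequences one block at a time. No extra ring precedes $s_0$. So by Lemma~\ref{lem:steps} on $[0,s_0)$, the expected number of choices for block $0$ is at most $|V|/(es_0)\le|V|/t_0$. Now let $j\ge1$ and fix the items of blocks $0,\dots,j-1$. By (\ref{eq:lag}), they determine all extra rings before $s_j$. Whether these blocks satisfy (\ref{eq:adm}) depends only on the rings before $s_{j-1}$. Conditioned on those rings, Lemma~\ref{lem:steps} on $[s_{j-1},s_j)$ bounds the expected number of choices for block $j$. Summing over the earlier blocks and using induction, we get
\[
a(t_0,\dots,t_{k-1})\le\frac{|V|}{t_0}\prod_{j=1}^pq_j\left(\frac{10}{e\,q_j\,g_{j-1}}\right)^{q_j}.
\]

\smallskip\noindent\emph{Integration.}
Since $g_p\le M$, we may multiply the integrand by $(M/g_p)^{10}$. After doing so, we relax the constraint $t_{k-1}\le M$ to $t_0\le M$. We integrate over the differences of consecutive times, first the $q_p$ differences between $t_{i_{p-1}}$ and $t_{i_p}$, then the preceding $q_{p-1}$, and so on. By (\ref{eq:lag}), each step has the form
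\[
q\left(\frac{10}{eqg}\right)^{q}\int_{(0,\infty)^q}\bigl((1-q/10)g+y_1+\dots+y_q\bigr)^{-10}\,dy=\rho_q\,g^{-10},
\]
where
\[
\rho_1=\frac{10}{9}\cdot\frac{0.9^{-9}}{e}\le\frac{10}{9},\qquad\rho_2=\frac{50}{72}\cdot\frac{0.8^{-8}}{e^2}\le\frac{25}{36}.
\]
Thus step $j$ replaces $g_j^{-10}$ by $\rho_{q_j}g_{j-1}^{-10}$. After the last step we have
\[
\Sigma\le\prod_{j=1}^p\rho_{q_j}\int_0^Mt_0^{11}\cdot\frac{|V|}{t_0}\left(\frac{2M}{t_0}\right)^{10}dt_0=2^{10}|V|M^{11}\prod_{j=1}^p\rho_{q_j}.
\]
Combining this with (\ref{eq:weight}) and summing over all patterns gives
\[
O(|V|M^{11})\sum_{p\ge0}(w_1\rho_1+w_2\rho_2)^p.
\]
The series converges, because $w_1\rho_1+w_2\rho_2\le0.11\cdot\frac{10}{9}+1.21\cdot\frac{25}{36}<0.97$.
\end{proof}

\subsection{Running Time}

\begin{lemma}\label{lem:greedy}
On any subgraph of $G$ of size $N'$, the Greedy algorithm uses $O(N'\sqrt B)$ processors and, with high probability, outputs $I$ in $O(\tau)$ time.
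\end{lemma}
\begin{proof}
There are $O(N')$ items and list entries. By Lemmas~\ref{lem:expandtime} and~\ref{lem:certify}, a phase takes $O(\log\log n)$ time and accepts only in-items. By Corollary~\ref{cor:levels} and Lemma~\ref{lem:phase}, with high probability all items are decided after $\lceil2L/(hT)\rceil=O(\log n/(\log\log n)^2)$ phases. At that point all in-items have been accepted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Apply Lemma~\ref{lem:greedy} to $G$. The ranks induce a uniformly random order of the items.
\end{proof}

\section{Linear-Work Algorithm}\label{sec:linear}

The Greedy algorithm is affordable on graphs of size $O(N/B)$. In this section we reduce the problem to two such graphs. The reduction combines two known effects: a greedy prefix lowers the maximum degree \cite{BFS12}, and accepting the local minima of a fresh random order removes half of the edges in expectation \cite{MRSZ11,BOSSS13}.

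\subsection{Algorithmic Framework}

The \emph{graph of} a set of items is the subgraph of $G$ that they induce in the case of MIS, and the subgraph formed by them and their ends in the case of matching. The \emph{residual graph} is the graph of the undecided items.

\begin{framed}
\noindent Linear-Work algorithm: \textsc{sample}; \textsc{shrink}; \textsc{finish}.

\smallskip
\noindent\textsc{sample}: choose each item independently with probability $1/B$; run the Greedy algorithm on the graph of the chosen items and accept its output.

\smallskip
\noindent\textsc{shrink}: repeat \{draw new ranks; \textsc{local-min}\} $\lceil\log_{4/3}B\rceil$ times; accept all undecided items that have no undecided neighbor.

\smallskip
\noindent\textsc{finish}: run the Greedy algorithm on the residual graph and accept its output.
\end{framed}

Each step accepts an independent set of undecided items, and the last step decides all items. So the output is an MIS of $\Gamma$.

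\subsection{Size Reduction}

\begin{lemma}\label{lem:sample}
With high probability, the graph of the chosen items has size $O(N/B)$, and after the \textsc{sample} the residual graph has maximum degree at most $D=O(B\log n)$.
\end{lemma}
\begin{proof}
For matching, the first claim is a Chernoff bound. For MIS, direct each edge toward an end of larger or equal degree, so that all outdegrees are at most $\sqrt{2m}$. The size is at most the sum, over the chosen vertices, of one plus the outdegree. This is a sum of independent terms of size $O(\sqrt N)$ with total mean $N/B$. It exceeds $2N/B$ with probability $\exp(-\Omega(\sqrt N/B))$.

For the second claim, let $t\ge1/B$ satisfy $1-e^{-t}=1/B$. The chosen items in their random order are distributed like the items of rank less than $t$ in rank order. Under this coupling, the undecided items are exactly those of $A_t$. By Lemma~\ref{lem:steps} on $[0,t)$, a given item is undecided and has at least $cB\ln n$ undecided neighbors with probability at most $n^{-c}$. A degree in the residual graph exceeds the largest such number of neighbors by at most one.
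\end{proof}

\begin{lemma}\label{lem:shrink}
With high probability, for every $i$ the residual graph has at most $m_i\coloneqq(3/4)^iN$ edges after $i$ iterations of the \textsc{shrink}. At the end of the \textsc{shrink} its size is $O(N/B)$.
\end{lemma}
\begin{proof}
Assume the degree bound of Lemma~\ref{lem:sample}. Suppose that an iteration starts with $m'\le m_i$ edges, and let $d(\cdot)$ denote the current degrees. For an ordered pair $(x,y)$ of adjacent vertices, consider the following event. For MIS, $x$ is the earliest among $x$, $y$, and their neighbors. For matching, $\{x,y\}$ is the earliest edge that touches $x$ or $y$. The event has probability at least $1/(d(x)+d(y))$, and it implies that $y$ loses all its edges. For a fixed $y$ these events are disjoint. So the expected number of removed edges is at least
\[
\frac12\sum_{(x,y)}\frac{d(y)}{d(x)+d(y)}=\frac{m'}{2}.
\]
The number of remaining edges depends on at most $2m_i$ independent ranks. One rank influences only whether the items within distance $2$ in $\Gamma$ become decided, so it changes this number by $O(D^3)$. By the bounded differences inequality \cite{McD89}, more than $3m_i/4$ edges remain with probability $\exp(-\Omega(m_i/D^6))$. This is $n^{-\omega(1)}$, since $m_i=\Omega(N/B)$. At the end there are at most $N/B$ edges and no isolated vertices.
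\end{proof}

\subsection{Implementation}

We cannot afford a global prefix sum in every iteration of the \textsc{shrink}. We therefore balance the load once, at random.

\begin{lemma}\label{lem:shrinktime}
With high probability, the \textsc{shrink} can be carried out in $O(\tau)$ time with $O(N/\tau)$ processors.
\end{lemma}
\begin{proof}
Let $g\coloneqq B^3$. Place the vertices of $G$ in a matrix with $g$ rows, leaving some cells blank. The number of columns is the power of two in $[N/g,2N/g)$. Rotate each row by an independent uniform offset. Each column gets $\lceil g/\tau\rceil$ processors and keeps the current adjacency arrays of its vertices in one compact array. Vertices that become isolated can wait for the last statement of the \textsc{shrink}, which takes $O(\tau)$ time.

The offsets do not affect which items are accepted. Condition on all other random choices, and assume the conclusions of Lemmas~\ref{lem:sample} and~\ref{lem:shrink}. After $i$ iterations, the length of the array of a column is a sum of $g$ independent terms in $[0,D]$. Its mean is at most $2m_ig/N=2(3/4)^ig$, and this bound is $\Omega(B^2)=\omega(D\log n)$. By a Chernoff bound, with high probability the length is at most $4(3/4)^ig$ for all columns and all $i$.

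Within a column, the next iteration consists of a constant number of elementwise steps and segmented prefix computations. These find the earliest item of each list, pass decisions along the lists, and compact the array. Using a balanced binary tree, they take $O((3/4)^i\tau+\log g)$ time. This bound is known in advance, so the columns can proceed in lockstep. Setting up the arrays takes $O(\tau+\log g)$ time in the same way. The total is $O(\tau+\log^2B)=O(\tau)$.
\end{proof}

\subsection{Running Time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:sample} and~\ref{lem:shrink}, both calls to the Greedy algorithm are on graphs of size $O(N/B)$. Extracting and renumbering these graphs, and marking the decided items afterwards, take a constant number of elementwise steps and global prefix sums. This is $O(\tau)$ time with $O(N/\tau)$ processors. By Lemma~\ref{lem:greedy}, each call takes $O(\tau)$ time with $O(N/\sqrt B)=O(N/\tau)$ processors. Lemma~\ref{lem:shrinktime} and a union bound complete the proof.
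\end{proof}

\section{Lower Bound}

Beame and H{\aa}stad \cite{BH89} proved that a deterministic PRIORITY CRCW PRAM with $\mathrm{poly}(k)$ processors needs $\Omega(\log k/\log\log k)$ time to compute the parity of $k$ bits. This holds even for nonuniform algorithms with unbounded memory and local computation.

A maximal matching of a clique reveals the parity of its size. For a graph given by its adjacency matrix, this already yields Theorem~\ref{thm:lower}. Adjacency arrays, however, give away the degrees. So we use graphs whose degrees do not depend on the bits.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Given bits $x_1,\dots,x_k$, we build a graph $G_x$. It has a \emph{hub} $c_{ij}$ for each ordered pair $i\ne j$. It also has $k^2$ \emph{copies}, each with its own vertices $a_i$ for all $i$ and $d_{ij}$ for all $i\ne j$. For each copy and each unordered pair $\{i,j\}$ we add a \emph{gadget} of three edges:
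\[
\begin{array}{ll}
\{a_i,a_j\},\ \{c_{ij},d_{ij}\},\ \{c_{ji},d_{ji}\}&\text{if }x_i=x_j=1,\\[2pt]
\{a_i,c_{ij}\},\ \{a_j,c_{ji}\},\ \{d_{ij},d_{ji}\}&\text{otherwise.}
\end{array}
\]
The graph is simple and has $\Theta(k^4)$ vertices and edges. Both versions of a gadget are perfect matchings on the same six vertices, so the degrees do not depend on $x$. Number the edges gadget by gadget. Then every word of the adjacency arrays depends on $O(1)$ bits of $x$.

The same holds for the line graph of $G_x$. The three edges of a gadget have the same total degree in the line graph in both versions, so their adjacency arrays fill a fixed segment of the input. The edges of the line graph correspond to pairs of positions within one adjacency array of $G_x$, so they can be numbered independently of $x$. Hence either graph can be written down in $O(1)$ time with $\mathrm{poly}(k)$ processors. An MIS of the line graph is a maximal matching of $G_x$.

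Consider any maximal matching of $G_x$. There are fewer than $k^2$ hubs, so in some copy no $a_i$ is matched to a hub. In every such copy, the vertices $a_i$ with $x_i=1$ form a clique and are matched only to each other. At most one of them is unmatched, and one is unmatched exactly when $\sum_ix_i$ is odd. So the parity can be read off in $O(1)$ time.

Now suppose that an algorithm for either problem succeeds within $t$ steps with probability at least $1/2$. Among $k+1$ independent runs, the probability that all fail for some $x$ is at most $2^k2^{-(k+1)}<1$. So we can fix their random choices in such a way that at least one run succeeds for every $x$. Perform the runs in parallel for $t$ steps, test each output for being a maximal matching in $O(1)$ time, and use one that passes. This computes parity deterministically in $O(t+1)$ time with $\mathrm{poly}(k)$ processors. Taking $k=\Theta(n^{1/4})$ and padding with isolated vertices gives the theorem.
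\end{proof}

\section{Faster MPC Algorithm}

In this section we prove Theorem~\ref{thm:mpc}. We keep the reduction of \S\ref{sec:linear} and replace the Greedy algorithm by a faster one. A \emph{round} now means an MPC round.

\subsection{Algorithmic Framework}

The method $\textsc{advance}(U,x,y,h)$ takes an execution that has reached $x$ and brings it to $y$. Here $h$ is a power of two, and $U$ is a set of undecided items such that
\begin{equation}\label{eq:U}
\begin{gathered}
U\text{ contains all undecided in-items of level less than }y,\\
\text{and all undecided earlier neighbors of its members.}
\end{gathered}
\end{equation}

For $0\le i\le\log h$, let $W_i\coloneqq\lceil10\gamma^{(i+1)h}\rceil$. Let $D_j^i$ be the following digraph on the items of $U$ that are undecided when iteration $j$ begins. Each item points to the first $W_i$ of its undecided earlier neighbors, or to all of them if there are fewer. The method maintains a set $P_j^i$ of paths in $D_j^i$ of length at most $h/2^i$. Paths of length zero are allowed. The set $P_j^i$ is the partial expansion that will be used $i$ iterations later.

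\begin{framed}
\noindent$\textsc{advance}(U,x,y,h)$: for $j=1,\dots,\lceil(y-x)/h\rceil$:
\begin{enumerate}
\item For all $i=0,\dots,\log h$ in parallel:\label{st:paths}
\begin{enumerate}
\item If $j=1$ or $i=\log h$, let $P_j^i$ consist of all paths in $D_j^i$ of length at most $h/2^i$.
\item Otherwise, take the paths of $P_{j-1}^{i+1}$ that lie in $D_j^i$, and let $P_j^i$ consist of all concatenations of two of them.
\end{enumerate}
\item For each undecided $v\in U$: send to one machine the paths of $P_j^0$ that start at $v$, together with the key and the number of undecided earlier neighbors of each item on them. Accept $v$ if the edges of these paths support a certificate for $v$.\label{st:local}
\end{enumerate}
\end{framed}

Step~(\ref{st:local}) needs no exhaustive search. The machine scans its items in rank order. It marks an item ``out'' if the item points to one marked ``in''. It marks an item ``in'' if the item points to as many items marked ``out'' as it has undecided earlier neighbors.

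The main algorithm calls \textsc{advance} on ranges of levels whose lengths first halve and then double. Let $L$ be as in Corollary~\ref{cor:levels}, and take $R\ge\gamma^L$. Let $z_0=\Theta(\log\log n)$ be a power of two with $\gamma^{z_0/2}\ge\log^{12}n$. The values $h(z)=\Theta(\sqrt z)$ are fixed in \S\ref{sec:budget}.

\begin{framed}
\noindent Faster Greedy algorithm: draw the ranks, and then:
\begin{enumerate}
\item For $z=L/2,L/4,\dots,z_0$: let $U$ be the set of undecided items with key at most $\lceil R\gamma^{-z/11}\rceil$; run $\textsc{advance}(U,-2z,-z,h(z))$.\label{st:down}
\item Repeat \{\textsc{local-min}\} $2z_0$ times.\label{st:mid}
\item For $z=z_0,2z_0,\dots,L/2$: let $U$ be the set of all undecided items; run $\textsc{advance}(U,z,2z,h(z))$.\label{st:up}
\end{enumerate}
Abort if $|U|>|V|\gamma^{-z/22}$ before a call, or if an item is undecided at the end.
\end{framed}

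\subsection{Correctness}

By Lemma~\ref{lem:sound}, only in-items are accepted. So a run with distinct keys that does not abort outputs $I$.

\begin{lemma}\label{lem:advance}
If the execution has reached $x$ and $U$ satisfies (\ref{eq:U}), then after $\textsc{advance}(U,x,y,h)$ the execution has reached $y$.
\end{lemma}
\begin{proof}
Call a path \emph{$(j,i)$-relevant} if it has length at most $h/2^i$, starts at an item of level less than $x+(j+i)h$, and follows strong arcs through items of $U$ that are undecided when iteration $j$ begins. We prove two claims by induction on $j$. First, $P_j^i$ contains all $(j,i)$-relevant paths. Second, after iteration $j$ the execution has reached $\min\{y,x+jh\}$.

When iteration $j$ begins, the execution has reached $x+(j-1)h$. Every item on a $(j,i)$-relevant path has level less than this value plus $(i+1)h$. By Lemma~\ref{lem:small}(i), it has arcs to fewer than $W_i$ undecided items, and these are its first undecided earlier neighbors. So the path lies in $D_j^i$. This proves the first claim if $j=1$ or $i=\log h$. Otherwise, split the path into two paths of length at most $h/2^{i+1}$. Both are $(j-1,i+1)$-relevant, because the sum of the two indices is unchanged. So both are in $P_{j-1}^{i+1}$, and their concatenation is in $P_j^i$.

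For the second claim, let $v$ be an undecided in-item of level less than $\min\{y,x+jh\}$. By (\ref{eq:U}) and Lemma~\ref{lem:small}(ii), all paths of its witness tree are $(j,0)$-relevant. So $v$ is accepted in Step~(\ref{st:local}), and the last claim of Lemma~\ref{lem:small} applies.
\end{proof}

\subsection{Rounds and Memory}\label{sec:budget}

\begin{lemma}\label{lem:advancecost}
There is a constant $\kappa$ with the following property. If $2^{\kappa h^2}\le n^{\delta/2}$, then on a graph of size $N'$ the \textsc{advance} takes $O((y-x)/h+\log h+1)$ rounds and $O(N'+|U|\,2^{\kappa h^2})$ words.
\end{lemma}
\begin{proof}
The number of paths of $P_j^i$ that start at a given item is at most
\[
2W_i^{h/2^i}=2^{O((i+1)h^2/2^i)}=2^{O(h^2)}.
\]
The bound keeps this form if we count pairs of paths, multiply by the length of a path, and sum over $i$. Only the sets of two consecutive iterations are stored. We also have $W_i=2^{O(h^2)}$.

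To build $D_j^i$, sort the undecided entries of every list by key, and let each item of $U$ look up the first $W_i$ entries of its lists. The sorted lists also give the numbers of undecided earlier neighbors. To test whether a path lies in $D_j^i$, look up each of its edges. To concatenate, number the paths that start at each item, and let each path look up all those that start at its last item. Duplicates are removed by sorting. So each iteration takes $O(1)$ rounds, except the first, which finds its paths by $O(\log h)$ doublings.
\end{proof}

In a call with parameter $z$, each item of $U$ gets the budget $b(z)\coloneqq\min\{\gamma^{z/22},n^{\delta/2}\}$. We let $h(z)$ be the largest power of two with $2^{\kappa h(z)^2}\le b(z)$. Since $z_0\le z=O(\log n)$, we have $h(z)=\Theta(\sqrt z)$.

\begin{lemma}\label{lem:faster}
On any subgraph of $G$ of size $N'$, the Faster Greedy algorithm takes $O(\sqrt{\log n})$ rounds and $O(N')$ words. With probability $1-o(1)$ it does not abort.
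\end{lemma}
\begin{proof}
The abort rule ensures $|U|\,b(z)\le|V|$, which gives the memory bound. By Lemma~\ref{lem:advancecost}, a call with parameter $z$ takes $O(\sqrt z)$ rounds. The values of $z$ are powers of two, so the total is $O(\sqrt L+z_0)=O(\sqrt{\log n})$.

We claim that with probability $1-o(1)$ all of the following hold:
\begin{enumerate}
\item[(a)] the keys are distinct and all levels lie in $(-L,L)$;
\item[(b)] $\sum_v\phi(v)\le|V|\log^{12}n$;
\item[(c)] for each $z$ in Step~(\ref{st:down}), at most $|V|\gamma^{-z/22}$ items have key at most $\lceil R\gamma^{-z/11}\rceil$.
\end{enumerate}
For (a) use Corollary~\ref{cor:levels}, and for (b) use Lemma~\ref{lem:potential} and Markov's inequality. In (c) the expected number of items is at most $2|V|\gamma^{-z/11}$. So (c) fails with probability at most $\sum_z2\gamma^{-z/22}=o(1)$.

Assume (a)--(c). Initially the execution has reached $-L$. An in-item of level less than $-z$ has rank less than $\gamma^{-z/11}$, and hence key at most $\lceil R\gamma^{-z/11}\rceil$. So the sets $U$ in Step~(\ref{st:down}) satisfy (\ref{eq:U}), and by (c) they cause no abort. By Lemma~\ref{lem:advance} the execution reaches $-z_0$. By Corollary~\ref{cor:vanilla}, Step~(\ref{st:mid}) brings it to $z_0$.

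In Step~(\ref{st:up}), condition (\ref{eq:U}) is trivial. When the execution has reached $z\ge z_0$, every undecided item has potential at least $\gamma^z$. So (b) gives
\[
|U|\le|V|\gamma^{-z}\log^{12}n\le|V|\gamma^{-z/2}.
\]
Hence there is no abort, and the call brings the execution to $2z$. In the end it reaches $L$, and all items are decided.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mpc}}

\begin{proof}[Proof of Theorem~\ref{thm:mpc}]
Run the Linear-Work algorithm. Replace each of its two calls to the Greedy algorithm by $\Theta(\log n)$ parallel runs of the Faster Greedy algorithm with independent ranks, and use any run that does not abort. By Lemma~\ref{lem:faster}, such a run exists with high probability.

By a union bound, the conclusion of Lemma~\ref{lem:sample} holds for the greedy solutions of all runs in the \textsc{sample}, and hence for the one that is used. So Lemma~\ref{lem:shrink} applies, and both calls are on graphs of size $O(N/B)$. All runs together take $O(\sqrt{\log n})$ rounds and $O((N/B+n^{\delta})\log n)=O(N)$ words. The \textsc{shrink} takes $O(\log B)=O(\log^{1/3}n)$ rounds and $O(N)$ words. Extracting the two graphs takes $O(1)$ rounds.
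\end{proof}

\end{document}
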